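\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[inner=30mm,outer=30mm,textheight=225mm]{geometry}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RP{\mathbb{RP}}
\def\NN{\mathfrak{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Cobordism Classes of Affine and Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Closed flat Riemannian manifolds are boundaries. We show that almost nothing of this survives without the metric: every closed manifold with even Euler characteristic is cobordant to a closed affine manifold. Hence the vanishing of the top Stiefel--Whitney number, predicted by Chern's conjecture, is the only restriction that an affine structure can put on an unoriented cobordism class. For flat connections with torsion we solve the realisation problem completely. In dimension at least three, every unoriented class contains a connected manifold with flat tangent bundle, and an oriented class does so exactly when its Pontryagin numbers vanish. In particular, in each even dimension at least four, every integer is the Euler characteristic of a closed connected manifold with flat tangent bundle.
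\end{abstract}

\noindent\textbf{AMS Classification} 57R75, 57R20; 53C05\\
\textbf{Keywords} Affine manifolds, flat bundles, cobordism, Stiefel--Whitney numbers

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:introduction}

A smooth manifold is \emph{flat} if its tangent bundle carries a connection with curvature zero. No metric is assumed. It is \emph{affine} if the connection can also be chosen without torsion, or equivalently if the manifold has an atlas whose transition functions are restrictions of affine maps of $\RR^n$. Since the work of Benz\'ecri~\cite{Benzecri} and Milnor~\cite{Milnor-1958}, who showed that the only closed surfaces of either kind are the torus and the Klein bottle, a basic problem has been to decide which characteristic numbers such manifolds can have. See~\cite{Kamber-Tondeur} for the early theory. By the theorems of Thom~\cite{Thom} and Wall~\cite{Wall}, for Stiefel--Whitney and Pontryagin numbers this amounts to asking which cobordism classes they represent.

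Most known results are vanishing theorems. The Pontryagin numbers of a closed oriented flat manifold are zero by Chern--Weil theory. Chern conjectured that closed affine manifolds have zero Euler characteristic. This was proved by Kostant and Sullivan for complete structures~\cite{Kostant-Sullivan}, by Hirsch and Thurston for amenable holonomy~\cite{Hirsch-Thurston}, and by Klingler in the presence of a parallel volume form~\cite{Klingler}. When there is a parallel Riemannian metric, Hamrick and Royster proved that the manifold is a boundary, so that all of its Stiefel--Whitney numbers vanish~\cite{Hamrick-Royster}. In the opposite direction, Smillie constructed closed flat manifolds, with torsion, whose Euler characteristics are non-zero even numbers~\cite{Smillie}. His examples are stably parallelisable, hence they are boundaries too. For a neighbouring geometry, Chen recently found closed hyperbolic manifolds that do not bound~\cite{Chen}.

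In this paper we solve the realisation problem for flat manifolds, and we solve the unoriented problem for affine manifolds up to the single number that Chern's conjecture is about. All manifolds are smooth and of positive dimension, and cobordism is unoriented unless stated otherwise.

\begin{thm}
\label{thm:affine}
Every closed manifold with even Euler characteristic is cobordant to a closed affine manifold. The latter can be taken to be a finite disjoint union of quotients $\Omega/\Gamma$, where $\Omega\subset\RR^n$ is a domain and $\Gamma$ is a virtually abelian group of affine maps with diagonal linear parts.
\end{thm}

In odd dimensions, therefore, every cobordism class is affine. In even dimensions the affine classes form a subgroup of index at most two. We do not decide whether the index is two, which is Chern's conjecture modulo~$2$. Our second result shows that a proof would have to use the vanishing of the torsion.

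\begin{thm}
\label{thm:flat}
Let $M$ be a closed manifold of dimension $n\geq3$.
\begin{enumerate}
\item $M$ is cobordant to a closed connected flat manifold with the same Euler characteristic.
\item If $M$ is oriented, then it is oriented cobordant to a closed flat manifold if and only if its Pontryagin numbers vanish. In this case the flat manifold can be chosen connected and with the same Euler characteristic as $M$.
\end{enumerate}
In particular, for every even $n\geq4$, every integer is the Euler characteristic of a closed connected flat $n$--manifold.
\end{thm}

The proof of Theorem~\ref{thm:affine} is explicit. Conner and Floyd showed that a class with even Euler characteristic contains a fibre bundle over the circle~\cite{Conner-Floyd}, and Stong used projective bundles over products of projective spaces as generators of the cobordism ring in his study of fibring questions~\cite{Stong-1973}. Outside dimension five our generators belong to Stong's family. We put affine structures on them by a fibrewise version of the classical Hopf manifold, which uses up one dilating coordinate of the base. Affine manifolds of this general type appear in the work of Benz\'ecri~\cite{Benzecri}, Sullivan and Thurston~\cite{Sullivan-Thurston} and Benoist~\cite{Benoist}. The difficulty is that the classes with even Euler characteristic form an ideal, so one has to multiply by projective spaces, which are not affine. We overcome it by choosing every generator with one dilating coordinate to spare.

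The proof of Theorem~\ref{thm:flat} is not constructive. It combines Suslin's theorems on the homology of the discrete group $\GL_n(\RR)$~\cite{Suslin-stability,Suslin-local} with the connected sum argument of Smillie~\cite{Smillie}.

\medskip
Section~\ref{sec:cobordism} collects what we need about the cobordism ring, and \S\ref{sec:blocks} introduces the affine building blocks. In \S\ref{sec:affine} we prove Theorem~\ref{thm:affine}, beginning with dimensions four and five. Theorem~\ref{thm:flat} is proved in \S\ref{sec:flat}, independently of the earlier sections. In \S\ref{sec:properties} we draw some consequences and give orientable affine examples.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cobordism ring}
\label{sec:cobordism}

Cohomology has coefficients in $\ZZ/2$ unless others are shown. We write $\eps^k$ for the trivial bundle of rank $k$, and $\NN_*$ for the unoriented cobordism ring. Let $s_n$ be the polynomial in the Stiefel--Whitney classes which is additive under Whitney sums and equals $w_1^n$ on line bundles. For a closed $n$--manifold $M$, put $s_n[M]=\langle s_n(TM),[M]\rangle$.

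\begin{thm}[Thom~\cite{Thom}; see also~\cite{Stong-1968}]
\label{thm:thom}
For every $n\geq 2$ that is not of the form $2^j-1$, let $M_n$ be a closed $n$--manifold with $s_n[M_n]=1$. Then $\NN_*$ is the polynomial algebra over $\ZZ/2$ on the classes $[M_n]$.
\end{thm}

One may take $M_2=\RP^2$. We call $n$ \emph{admissible} if $n\geq4$ and $n+1$ is not a power of two.

\subsection{Classes with even Euler characteristic}

The Euler characteristic modulo $2$ is the top Stiefel--Whitney number. It is a multiplicative cobordism invariant, so the homogeneous classes on which it vanishes span a graded ideal $J\subset\NN_*$.

\begin{lem}
\label{lem:basis}
For every admissible $n$, let $Y_n$ be a closed $n$--manifold with $s_n[Y_n]=1$ and $\chi(Y_n)=0$. Then $J$ is spanned over $\ZZ/2$ by the classes of
\begin{equation}
\label{eq:monomials}
\RP^{2h}\times Y_{n_1}\times\dots\times Y_{n_r},\qquad h\geq0,\quad r\geq1.
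\end{equation}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:thom}, the ring $\NN_*$ is polynomial on $[\RP^2]$ and the classes $y_n=[Y_n]$. Since $\chi(\RP^2)=1$, the ideal $J$ is generated by the $y_n$. As $\chi(\RP^{2h})=1$, we have $[\RP^{2h}]\equiv[\RP^2]^h$ modulo $J$, and so
$$
[\RP^{2h}]\,y_{n_1}\cdots y_{n_r}\equiv[\RP^2]^h\,y_{n_1}\cdots y_{n_r}\pmod{J^{r+1}}.
$$
For fixed $r$, the right hand sides span $J^r/J^{r+1}$. The ideal $J^r$ vanishes in degrees less than $4r$, hence the statement follows in each degree by descending induction on $r$.
\end{proof}

\subsection{Projective bundles}

Let $B$ be a closed connected $b$--manifold. For $\ell\in H^1(B)$, we denote by $L_\ell$ the line bundle with $w_1(L_\ell)=\ell$. Consider
$$
\xi=L_{\ell_1}\oplus\dots\oplus L_{\ell_k},\qquad k\geq2,\qquad \overline w(\xi)=\prod_{j=1}^k(1+\ell_j)^{-1}.
$$
The projective bundle $P(\xi)$ has dimension $n=b+k-1$. Let $\lambda$ be its tautological line bundle and $a=w_1(\lambda)$. We omit pullbacks from the notation, and write $\int$ for evaluation on $[P(\xi)]$.

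\begin{lem}
\label{lem:projective}
We have $s_n[P(\xi)]=\sum_{j}\int(a+\ell_j)^n$. Moreover, for $\beta\in H^i(B)$ with $0\leq i\leq b$,
$$
\int a^{n-i}\beta=\langle\beta\,\overline w(\xi),[B]\rangle .
$$
\end{lem}

\begin{proof}
Both formulas are standard. The first follows from $TP(\xi)\oplus\eps^1\cong TB\oplus(\lambda\otimes\xi)$, because $s_n(TB)=0$ for $n>b$. For the second, $H^*(P(\xi))$ is free over $H^*(B)$ on $1,a,\dots,a^{k-1}$, with the relation $\prod_j(a+\ell_j)=0$. Integration over the fibre takes the coefficient of $a^{k-1}$. By the relation and induction on $j$, it sends $a^{k-1+j}$ to $\overline w_j(\xi)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Affine building blocks}
\label{sec:blocks}

Let $\Omega\subset\RR^n$ be a domain, and let $\Gamma$ be a group of affine maps acting freely, properly discontinuously and cocompactly on $\Omega$. Then $\Omega/\Gamma$ is a closed connected affine manifold with holonomy group $\Gamma$. We call it a \emph{block} if $\Gamma$ is virtually abelian and its linear parts are diagonal. A product of blocks is a block.

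We say that a block has $r$ \emph{scales} if $\Omega=\Omega'\times\RR_{>0}^r$, where $\Omega'$ is a domain of $\RR^{n-r}$ (a point if $r=n$), and every $\gamma\in\Gamma$ has the form
$$
\gamma(p,t_1,\dots,t_r)=\big(\gamma'(p),\,c_1(\gamma)t_1,\dots,c_r(\gamma)t_r\big),\qquad c_i(\gamma)>0 .
$$
A homomorphism $\Gamma\to\{\pm1\}$ determines a line bundle over $\Omega/\Gamma$, and a class in $H^1(\Omega/\Gamma)$. More generally, a homomorphism $\rho$ from $\Gamma$ to the diagonal group $\{\pm1\}^k\subset\OO(k)$ determines a sum of $k$ line bundles $\xi_\rho=(\Omega\times\RR^k)/\Gamma$.

\begin{lem}
\label{lem:inflation}
Let $\Omega/\Gamma$ be a block with $r\geq1$ scales, and let $\rho:\Gamma\to\{\pm1\}^k$ be a homomorphism with $k\geq2$. Then $P(\xi_\rho)$ is a block with $r-1$ scales and with group $\Gamma\times\{\pm1\}$. In particular, $\RP^{k-1}\times(\Omega/\Gamma)$ is a block with $r-1$ scales.
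\end{lem}

\begin{proof}
Single out the last scale by writing $\Omega=\Omega''\times\RR_{>0}$ and $\gamma(q,t)=(\gamma''(q),c(\gamma)t)$. Let $\Gamma\times\{\pm1\}$ act on the domain $\Omega''\times(\RR^k\setminus\{0\})$ by
$$
(\gamma,\delta)(q,v)=\big(\gamma''(q),\ \delta\,c(\gamma)\rho(\gamma)v\big).
$$
These maps are affine with diagonal linear parts, and the other $r-1$ scales are untouched. The diffeomorphism $(q,v)\mapsto\big((q,|v|),v/|v|\big)$ onto $\Omega\times S^{k-1}$ turns the action into
$$
(\gamma,\delta)(\omega,\theta)=\big(\gamma\omega,\ \delta\rho(\gamma)\theta\big).
$$
This action is properly discontinuous and cocompact. It is free, because a fixed point forces $\gamma=1$ and then $\delta=1$. The quotient is $(\Omega\times\RP^{k-1})/\Gamma=P(\xi_\rho)$. The last assertion is the case where $\rho$ is trivial.
\end{proof}

We are going to use three families of blocks as bases.

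\medskip
\textbf{Tori.} Let the $i$--th generator of $\ZZ^r$ double the $i$--th coordinate of $\RR^r_{>0}$. The quotient $T^r$ is a block with $r$ scales. The basis of $H^1(T^r)$ dual to these generators will be denoted $u_1,\dots,u_r$. Then $u_i^2=0$, and $u_1\cdots u_r$ is the top class.

\medskip
\textbf{Products with a projective space.} By Lemma~\ref{lem:inflation}, the product $\RP^m\times T^r$ is a block with $r-1$ scales and group $\ZZ^r\times\{\pm1\}$. The characters of this group give the classes $u_i$ and the generator $x$ of $H^1(\RP^m)$.

\medskip
\textbf{The Klein bottle times a circle.} On $\RR\times\RR_{>0}^2$, consider the maps
$$
g_0(p,t_1,t_2)=(p+1,t_1,t_2),\quad g_1(p,t_1,t_2)=(-p,2t_1,t_2),\quad g_2(p,t_1,t_2)=(p,t_1,2t_2).
$$
The quotient by the group they generate is $K\times S^1$, where $K$ is the Klein bottle. It is a block with two scales. Let $y$ be the class of the character which is $-1$ on $g_0$ and $1$ on $g_1,g_2$. Let $z$ be the class of the character which is $-1$ on $g_2$ and $1$ on $g_0,g_1$. The circle $\{t_1=1\}\subset K$ is Poincar\'e dual to $w_1(K)$, and $y$ is non-zero on it. By Wu's formula, $y^2=w_1(K)y\neq0$. Thus $y^3=z^2=0$, and $y^2z$ is the top class of $K\times S^1$.

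%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Affine manifolds in a cobordism class}
\label{sec:affine}

For every admissible $n$ we now construct a block $Y_n$ of dimension $n$, with one scale and with $s_n[Y_n]=1$. Each of them fibres over a manifold with a circle factor, so $\chi(Y_n)=0$.

\subsection{Dimensions four and five}
\label{subsec:low}

Let $Y_4=P(L_{u_1}\oplus L_{u_2}\oplus\eps^1)$, over $T^2$. Unwinding Lemma~\ref{lem:inflation}, this is the quotient of $\RR_{>0}\times(\RR^3\setminus\{0\})$ by the group generated by
$$
\operatorname{diag}(2,-1,1,1),\qquad \operatorname{diag}(1,2,-2,2),\qquad \operatorname{diag}(1,-1,-1,-1).
$$
The first coordinate is a scale. Here $\overline w=(1+u_1)(1+u_2)$ and $(a+u_i)^4=a^4$, so Lemma~\ref{lem:projective} gives
$$
s_4[Y_4]=3\int a^4=\langle u_1u_2,[T^2]\rangle=1 .
$$
Thus the affine manifold $Y_4$ is not a boundary. It is cobordant to $\RP^4\sqcup(\RP^2\times\RP^2)$.

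Next let $Y_5=P(L_y\oplus L_z\oplus\eps^1)$, over $K\times S^1$. By Lemma~\ref{lem:inflation} it is a block with one scale. We have $\overline w=(1+y+y^2)(1+z)$, whence
$$
\int a^5=\int a^4y=\int a^4z=1 .
$$
Since $\ell^4=0$ for every class $\ell\in H^1(K\times S^1)$, we have $(a+\ell)^5=a^5+a^4\ell$. Therefore
$$
s_5[Y_5]=\int\big(3a^5+a^4y+a^4z\big)=1 .
$$

\subsection{General case}
\label{subsec:general}

For even $n\geq4$, define
$$
Y_n=P\big(L_{u_1}\oplus L_{u_2}\oplus\eps^{n-3}\big)\quad\text{over }T^2 .
$$

\begin{lem}
\label{lem:even}
For even $n\geq4$, the $n$--manifold $Y_n$ is a block with one scale, and $s_n[Y_n]=1$.
\end{lem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:inflation}. As $n$ is even and $u_i^2=0$, we have $(a+u_i)^n=a^n$. The bundle has rank $n-1$ and $\int a^n=\langle u_1u_2,[T^2]\rangle=1$. Hence $s_n[Y_n]=n-1=1$.
\end{proof}

The remaining admissible dimensions are odd and at least nine. For such an $n$, write
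$$
n+1=m(2q+1),\qquad m\geq2\text{ a power of two},\quad q\geq1 .
$$
Then $n\geq m+7$. This is clear if $m=2$, and follows from $n\geq 3m-1$ if $m\geq4$. Furthermore $n-1=2qm+(m-2)$, so $m$ does not occur in the binary expansion of $n-1$. By Pascal's rule and Lucas' theorem,
\begin{equation}
\label{eq:binomial}
\sum_{i=0}^m\binom ni\equiv\binom{n-1}{m}\equiv0\pmod 2 .
\end{equation}
Define
$$
Y_n=P\big(L_x\oplus L_{u_1}\oplus L_{u_2}\oplus L_{u_3}\oplus\eps^{\,n-m-6}\big)\quad\text{over }\RP^m\times T^3 .
$$

\begin{lem}
\label{lem:odd}
For odd admissible $n\geq9$, the $n$--manifold $Y_n$ is a block with one scale, and $s_n[Y_n]=1$.
\end{lem}

\begin{proof}
The base has dimension $m+3$ and the fibre has dimension $n-m-3$. The base is a block with two scales, so Lemma~\ref{lem:inflation} leaves one. The class
$$
\overline w=(1+x+\dots+x^m)(1+u_1)(1+u_2)(1+u_3)
$$
contains each non-zero monomial in $x,u_1,u_2,u_3$ exactly once. By Lemma~\ref{lem:projective}, it follows that $\int a^{n-i}\beta=1$ for every such monomial $\beta$ of degree $i$.

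We add up the contributions of the line bundles. That of $L_x$ is $\int(a+x)^n=\sum_{i\leq m}\binom ni$, which vanishes by~\eqref{eq:binomial}. That of $L_{u_i}$ is $\int(a^n+a^{n-1}u_i)=0$. Each trivial summand contributes $\int a^n=1$, and their number $n-m-6$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
By \S\ref{subsec:low} and Lemmas~\ref{lem:even} and~\ref{lem:odd}, the manifolds $Y_n$ satisfy the hypotheses of Lemma~\ref{lem:basis}. Hence a closed manifold with even Euler characteristic is cobordant to a disjoint union of products of the form~\eqref{eq:monomials}. (The zero class is also represented by a torus.) Since $Y_{n_1}$ has a scale, $\RP^{2h}\times Y_{n_1}$ is a block: this is trivial for $h=0$, and is Lemma~\ref{lem:inflation} for $h\geq1$. Its product with the blocks $Y_{n_2},\dots,Y_{n_r}$ is again a block.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
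\section{Flat manifolds in a cobordism class}
\label{sec:flat}

Fix $n\geq3$. To treat both parts of Theorem~\ref{thm:flat} at once, let $G=\GL_n(\RR)$ in the unoriented case, and let $G$ be its identity component $\GL_n^+(\RR)$ in the oriented case. We write $G^\delta$ for the same group with the discrete topology. Maps to $BG^\delta$ classify flat $G$--bundles, and the natural map $BG^\delta\to BG$ forgets the connection.

Let $B$ be either $BG^\delta$ or $BG$, with its universal vector bundle $\zeta$ of rank $n$. Denote by $\mathcal A(B)$ the bordism group of triples $(M,f,\varphi)$, where $M$ is a closed $n$--manifold, $f:M\to B$ is a map, and $\varphi$ is a \emph{stable} isomorphism between $TM$ and $f^*\zeta$. By the Pontryagin--Thom construction~\cite{Stong-1968}, $\mathcal A(B)$ is the $n$--th homotopy group of the Thom spectrum of the virtual bundle $\eps^n-\zeta$.

The isomorphism $\varphi$ identifies the orientation systems of $M$ and $f^*\zeta$. In the oriented case it therefore orients $M$. In both cases we can evaluate the twisted Euler class of $f^*\zeta$ on the twisted fundamental class of $M$, and we obtain a homomorphism $e:\mathcal A(B)\to\ZZ$. A closed $n$--manifold $M$, oriented if $G=\GL_n^+(\RR)$, defines through its tangent bundle an element $\tau(M)\in\mathcal A(BG)$ with $e(\tau(M))=\chi(M)$.

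\subsection{The stable problem}

We use the following theorem, in which $\GL(\RR)$ and $\OO$ are the stable groups.

\begin{thm}[Suslin]
\label{thm:suslin}
\leavevmode
\begin{enumerate}
\item The map $H_i(B\GL_n(\RR)^\delta;\ZZ)\to H_i(B\GL(\RR)^\delta;\ZZ)$ is an isomorphism for $i\leq n$~\cite{Suslin-stability}.
\item The map $B\GL(\RR)^\delta\to B\OO$ is an isomorphism on homology with finite coefficients~\cite{Suslin-local}.
\end{enumerate}
\end{thm}

\begin{lem}
\label{lem:relative}
$H_i(BG,BG^\delta;\ZZ/2)=0$ for all $i\leq n+1$.
\end{lem}

\begin{proof}
First let $G=\GL_n(\RR)$, so that $BG\simeq B\OO(n)$. The map $B\OO(n)\to B\OO$ is an isomorphism on homology modulo $2$ in degrees at most $n$. By Theorem~\ref{thm:suslin} and universal coefficients, the same is true of $BG^\delta\to BG$. The latter map is also surjective on homology modulo $2$ in every degree. Indeed, by the splitting principle this holds for $B\{\pm1\}^n\to B\OO(n)$, which factors through $BG^\delta$. The exact sequence of the pair gives the claim.

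The pair for $\GL_n^+(\RR)$ is a double cover $(\widetilde X,\widetilde A)$ of the pair $(X,A)$ for $\GL_n(\RR)$. The transfer sequence $H_i(X,A)\to H_i(\widetilde X,\widetilde A)\to H_i(X,A)$ is exact modulo $2$, so the oriented case follows.
\end{proof}

\begin{lem}
\label{lem:cokernel}
The cokernel of $\mathcal A(BG^\delta)\to\mathcal A(BG)$ has no element of order two.
\end{lem}

\begin{proof}
Let $C$ be the cofibre of the map between the two Thom spectra. It is connective, and the cokernel embeds in $\pi_n(C)$. By the Thom isomorphism and Lemma~\ref{lem:relative}, we have $H_i(C;\ZZ/2)=0$ for $i\leq n+1$. These are the integral homology groups of the cofibre $C/2$ of multiplication by $2$ on $C$. By the Hurewicz theorem, $\pi_{n+1}(C/2)=0$. The exact sequence
$$
\pi_{n+1}(C/2)\longrightarrow\pi_n(C)\xrightarrow{\ 2\ }\pi_n(C)
$$
shows that $\pi_n(C)$ has no element of order two.
\end{proof}

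When $n=2m$, we also need one explicit element. By Milnor's theorem~\cite{Milnor-1958}, the closed oriented surface $\Sigma$ of genus three carries a flat oriented plane bundle with Euler number $2$. This bundle has $w_2=0$, so it is stably trivial, and so is $T\Sigma$. The product of $m$ copies of the bundle, over $\Sigma^m$, thus defines an element
$$
\sigma\in\operatorname{im}\big(\mathcal A(BG^\delta)\to\mathcal A(BG)\big),\qquad e(\sigma)=2^m .
$$
The manifold underlying $\sigma$ is an oriented boundary.

\begin{lem}
\label{lem:stable}
Let $M$ be a closed $n$--manifold. In the oriented case, suppose that its Pontryagin numbers vanish. Then there is an element $\alpha\in\mathcal A(BG^\delta)$ whose underlying manifold is cobordant (respectively, oriented cobordant) to $M$, and such that $e(\alpha)=\chi(M)$.
\end{lem}

\begin{proof}
Let $\QQ^w$ be the rational orientation system of $\zeta$. By the rational Hurewicz and Thom isomorphisms, $\mathcal A(BG)\otimes\QQ\cong H_n(BG;\QQ^w)$. So an element has finite order if and only if all classes of $H^n(BG;\QQ^w)$ vanish on it.

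In the oriented case this cohomology group is $H^n(B\SO(n);\QQ)$. It is spanned by the monomials of degree $n$ in the Pontryagin classes and, for even $n$, the Euler class. In the unoriented case it is the subspace on which a change of orientation acts by $-1$. This is spanned by the Euler class for even $n$, and is zero for odd $n$. Consequently $\tau(M)$ has finite order if $n$ is odd, and $2^m\tau(M)-\chi(M)\sigma$ has finite order if $n=2m$.

In either case, the image of $\tau(M)$ in the cokernel of Lemma~\ref{lem:cokernel} has finite order $d$, and by that lemma $d$ is odd. If $n$ is odd, put $D=d$ and let $\alpha$ be a lift of $D\tau(M)$. If $n=2m$, choose a multiple $D$ of $d$ with $D\equiv1$ modulo $2^m$, and let $\alpha$ be a lift of
$$
D\,\tau(M)-\frac{(D-1)\chi(M)}{2^m}\,\sigma .
$$
Then $e(\alpha)=\chi(M)$, and the underlying cobordism class is $D[M]$ with $D$ odd. It remains to see that $2[M]=0$. This is automatic in $\NN_*$. In the oriented case, a class with zero Pontryagin numbers has finite order~\cite{Thom}, and every class of finite order is killed by $2$~\cite{Wall}.
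\end{proof}

\subsection{From stable isomorphisms to isomorphisms}

The next lemma is a version of Smillie's argument~\cite{Smillie} that does not require stable parallelisability.

\begin{lem}
\label{lem:destabilise}
Let $(N,f,\varphi)$ represent $\alpha\in\mathcal A(BG^\delta)$, with $N$ connected. Then some connected sum of $N$ with copies of $S^1\times S^{n-1}$ and $S^2\times S^{n-2}$ is flat, and has Euler characteristic $e(\alpha)$.
\end{lem}

\begin{proof}
Let $E=f^*\zeta$, a flat bundle of rank $n$. The space $\OO/\OO(n+1)$ is $n$--connected, so up to homotopy $\varphi$ comes from an isomorphism
$$
TN\oplus\eps^1\cong E\oplus\eps^1=:V .
$$
The two trivial summands give nowhere zero sections $\nu$ and $\nu_0$ of $V$, with quotient bundles $TN$ and $E$ respectively. The sphere bundle of $V$ has fibre $S^n$ and the same orientation system $\ZZ^w$ as $N$. Hence the only obstruction to a homotopy from $\nu$ to $\nu_0$ through nowhere zero sections is a difference class
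$$
o\in H^n(N;\ZZ^w)\cong\ZZ .
$$
If $o=0$, then $TN\cong E$ compatibly with the identification of orientation systems. In that case $N$ is flat and $\chi(N)=e(\alpha)$.

We show that connected sums can change $o$ by any integer. Identify a disc $\Delta\subset N$ with a disc in the hyperplane $\RR^n\subset\RR^{n+1}$, and choose a flat frame of $E$ over $\Delta$ with the matching orientation. After a homotopy of $\varphi$, we may assume that $V|_\Delta=\Delta\times\RR^{n+1}$, that $TN$ and $E$ are both the horizontal subbundle there, and that $\nu=\nu_0$ is the vertical unit vector.

For $j\in\{1,2\}$, take a small copy of $W_j=S^j\times D^{n+1-j}$ above $\Delta$, and join it to the lower half-space by a boundary connected sum. This replaces $\Delta$ by a hypersurface $\Delta'\cong\Delta\#(S^j\times S^{n-j})$, which agrees with $\Delta$ near the boundary. Extend $E$ over $\Delta'$ as the trivial flat bundle, and extend $\nu_0$ as a constant section. The new bundle $E$ is the pullback of the old one by a collapsing map of degree one, so its Euler number is unchanged. The splitting of $\RR^{n+1}$ into the tangent and normal spaces of $\Delta'$ extends $\varphi$, and $\nu$ becomes the Gauss map of $\Delta'$.

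By Hopf's theorem, the Gauss map of the boundary of a compact domain $W\subset\RR^{n+1}$ has degree $\chi(W)$. Comparing a ball with its boundary connected sum with $W_j$, we find that the Gauss map of $\Delta'$ has degree $\chi(W_j)-1=(-1)^j$ relative to $\partial\Delta'$. Thus, up to one overall sign, the two operations change $o$ by $-1$ and $+1$. Repeating the appropriate one in disjoint subdiscs of $\Delta$, we reach $o=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
A flat bundle has zero real Pontryagin classes by Chern--Weil theory, and Pontryagin numbers are invariants of oriented cobordism. This proves the necessity in~(2).

For existence, take $\alpha$ from Lemma~\ref{lem:stable}. As $BG^\delta$ is connected, surgeries on $0$--spheres give a connected representative of $\alpha$. Now apply Lemma~\ref{lem:destabilise}. Connected sums with products of spheres change neither the unoriented nor the oriented cobordism class, so~(1) and~(2) follow.

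Finally, let $n\geq4$ be even. Starting from $S^n$ or $\RP^n$, and taking connected sums with $S^1\times S^{n-1}$ and $S^2\times S^{n-2}$, one obtains closed manifolds with every Euler characteristic. Part~(1) gives the last assertion.
\end{proof}

The hypothesis $n\geq3$ is needed, as by~\cite{Milnor-1958} the class of $\RP^2$ contains no flat surface.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of the affine representatives}
\label{sec:properties}

\subsection{Holonomy and dimension}

Hirsch and Thurston proved that a closed affine manifold with amenable holonomy group has zero Euler characteristic~\cite{Hirsch-Thurston}. The holonomy group of a block is virtually abelian, so for this class of structures Theorem~\ref{thm:affine} is sharp.

\begin{cor}
A closed manifold is cobordant to a closed affine manifold all of whose components have amenable holonomy if and only if its Euler characteristic is even.
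\end{cor}

The representatives in Theorem~\ref{thm:affine} need not be connected, but the products~\eqref{eq:monomials} are.

\begin{cor}
There is a closed connected affine $n$--manifold which is not a boundary if and only if $n\geq4$.
\end{cor}

\begin{proof}
We have $\NN_1=\NN_3=0$, and closed affine surfaces have zero Euler characteristic~\cite{Benzecri}, hence they bound. For even $n\geq4$ take $Y_n$. For odd $n\geq5$ take $\RP^{n-5}\times Y_5$, whose class is non-zero because $\NN_*$ has no zero divisors.
\end{proof}

\subsection{Orientability}

We have not determined which oriented cobordism classes contain affine manifolds. However, if one gives up the spare scale, the odd generators of dimension at least nine can be made orientable.

\begin{lem}
For every odd admissible $n\geq9$, there is an orientable block $Z_n$ of dimension $n$ with $s_n[Z_n]=1$. In particular, $Z_n$ has order two in the oriented cobordism group.
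\end{lem}

\begin{proof}
Let $m$ be as in \S\ref{subsec:general}, and let $Z_n=P(\xi)$ for
$$
\xi=L_x\oplus L_{u_1}\oplus L_{u_2}\oplus L_{u_1+u_2}\oplus\eps^{\,n-m-5}\quad\text{over }\RP^m\times T^2 .
$$
The base has one scale, so $Z_n$ is a block by Lemma~\ref{lem:inflation}. The rank $k=n-m-1$ is even and $w(\xi)=(1+x)(1+u_1u_2)$. Therefore $w_1(Z_n)=(m+1)x+ka+x=0$.

Next, $\overline w(\xi)=(1+x+\dots+x^m)(1+u_1u_2)$, so $\int a^{n-i}x^i=1$ for $0\leq i\leq m$. By~\eqref{eq:binomial}, the summand $L_x$ contributes zero to $s_n[Z_n]$. The classes $\ell$ of the other $k-1$ summands have square zero and add up to zero. Together they contribute
$$
\sum_\ell\int\big(a^n+a^{n-1}\ell\big)=(k-1)\int a^n=1 .
$$
Thus $Z_n$ is not a boundary. It has odd dimension, so twice its oriented class vanishes~\cite{Thom,Wall}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
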